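\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\I{\mathcal I}
\renewcommand\O{\mathcal O}
\newcommand\ab{\bar a}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[The converse to slope stability for curves]
{\textbf{The converse to slope stability for Hilbert and Chow points of curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
Ross and Thomas showed that stability of a polarised variety forces a slope
inequality on each subscheme, and proved asymptotic converses for smooth
curves. We find sharp results for a fixed embedding and a fixed
linearisation. For $g\ge1$, $d\ge2g+1$ and $m\ge2$, the smooth linearly normal
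curves of genus $g$ and degree $d$ all have stable $m$th Hilbert point if and
only if they are all slope stable, if and only if $md(d-2g)>2g(d+1-g)$. For Chow
points stability persists to $d=2g$, and then the converse fails: for $g\ge11$
there are smooth linearly normal curves of degree $2g-1$ which are Chow slope
stable but Chow unstable.
\end{abstract}

\maketitle

\section{Introduction; Hilbert slope}

To apply the Hilbert-Mumford criterion to a projective variety one must control
every 1-parameter subgroup. Ross and Thomas \cite{RT} singled out those which come
from a subscheme $Z\subset X$, expressed their weights through a slope, and
deduced that stability implies slope stability. In the other direction they proved
that slope stability is equivalent to K-stability for smooth curves, and that a
uniform version of Chow slope stability implies Chow stability for smooth curves
of large degree. For surfaces the converse is false \cite{PR}, and in general one
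needs flags of subschemes \cite{Od}.

Both converses concern limits, in which the degree of the embedding or the degree
of the linearisation tends to infinity. Here we fix both. Let $X$ be a smooth
curve of genus $g\ge1$, embedded by all the sections of a line bundle $L$ of degree
$d$. Its $m$th Hilbert point is the quotient $S^mH^0(L)\to H^0(L^m)$. For an
effective divisor $Z\ne0$ and an integer $0<c\le d/\deg Z$, the weights of
\cite[\S4]{RT} lead to the \emph{Hilbert slopes}
\begin{equation} \label{slope}
H^m_c(\I_Z)=\frac{m^2\sum_{j=1}^{c}h^0(L\otimes\I_Z^j)}
{\sum_{j=1}^{mc}h^0(L^m\otimes\I_Z^j)}\,,
\qquad H^m(X)=\frac{m\,h^0(L)}{h^0(L^m)}\,.
\end{equation}
We call $(X,L)$ \emph{$m$-slope stable} if $H^m_c(\I_Z)<H^m(X)$ for all $Z$ and $c$,
and \emph{$m$-slope semistable} if the weak inequalities hold. As $m\to\infty$ the
slopes (\ref{slope}) become the Chow slopes of \cite[\S7]{RT}.

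Our main result (Theorem \ref{main}) is the following. \emph{Fix $g\ge1$,
$d\ge2g+1$ and $m\ge2$. Then every $(X,L)$ has stable $m$th Hilbert point if and
only if every $(X,L)$ is $m$-slope stable, if and only if}
\begin{equation} \label{wall}
m\ >\ \frac{2g\,(d+1-g)}{d\,(d-2g)}\,.
\end{equation}
\emph{The same holds for semistability, with $\ge$ in place of $>$.} The
inequality (\ref{wall}) is itself a slope inequality, that of a Weierstrass point
$p$ on a hyperelliptic curve with $L=\O(dp)$. So this one subscheme decides the
question for all 1-parameter subgroups on all curves.

Mumford \cite{Mu} proved Chow stability for $d\ge2g+1$, and Gieseker \cite{Gi}
Hilbert stability for $m\gg0$; see \cite{Mo} for a survey and \cite{LW} for nodal
curves of large degree. For fixed $m$, Morrison and Swinarski \cite{MS} treated
certain very symmetric curves of low genus by computer. Alper, Fedorchuk and Smyth
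\cite{AFS} proved semistability of the generic canonical and bicanonical curve for
all $m\ge2$, and asked for which $m$ smooth pluricanonical curves are stable. For
$K_X^\nu$ with $\nu\ge2$ the answer can be read off from (\ref{wall}).

For Chow points we also find the exact range (Theorem \ref{chow}). \emph{Every smooth
linearly normal curve of degree $d\ge2g$ is Chow stable. For $g\ge11$ there are Chow
unstable ones in each degree $g+4\le d\le2g-1$, and in degree $2g-1$ there is one
which is Chow unstable but Chow slope stable.} Thus the converse sought in
\cite[\S7]{RT} fails for smooth curves in the first degree below the stable range.

The equivalence in Theorem \ref{main} is between statements about all curves of
given genus and degree. We do not classify the individual unstable curves when
(\ref{wall}) fails, nor do we find the least $m$ which works in degree $2g$.

Section \ref{sec:slope} derives the slope inequality. In Section \ref{sec:simplify}
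we bound the weight of any 1-parameter subgroup, on any curve, by a diagonal weight
on the monomial curve $y^2=x^{2g+1}$ and a small correction. The tools are those of
Castelnuovo theory, applied separately to a subfield of $\C(X)$ and to the quotient
by it. Section \ref{sec:converse} estimates the diagonal weight. It uses convex
hulls of weights, as in \cite[\S4]{Mu} and \cite[\S6]{RT}, and averages of monomial
bases, as in \cite{AFS}. Chow points are treated in Section \ref{sec:chow} and
examples in Section \ref{sec:egs}.

\section{Notation}

We work over $\C$. The curve $X$ is smooth, connected and projective of genus
$g\ge1$, the line bundle $L$ is very ample of degree $d$, and $r=h^0(L)$. Until
Section \ref{sec:chow} we assume that $d\ge2g+1$ and $m\ge2$. Then $r=d+1-g$, and
$S^mH^0(L)$ maps onto $H^0(L^m)$, which has dimension $r_m=md+1-g$. Set
$$
\kappa=\frac{mr_m}r=m^2+\frac{m(m-1)(g-1)}r\,,\qquad \Phi=md(d-2g)-2gr.
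$$
So (\ref{wall}) says that $\Phi>0$. We write $\kappa(d)$ and $\Phi(d)$ when $d$ varies
with $g$ and $m$ fixed.

A \emph{weighted basis} is a basis $s_1,\ldots,s_r$ of $H^0(L)$ with integer weights
$0=\rho_1\le\ldots\le\rho_r$, not all zero. Let $U_t\subseteq H^0(L^m)$ be the span of
the degree $m$ monomials in the $s_j$ of weight at most $t$. The least total weight of a
monomial basis of $H^0(L^m)$ is
\begin{equation} \label{w}
w=\int_0^\infty(r_m-\dim U_t)\,dt.
\end{equation}
By the Hilbert-Mumford criterion \cite[\S2]{AFS}, the $m$th Hilbert point is stable if
and only if
\begin{equation} \label{HM}
w<\kappa\sum_j\rho_j
\end{equation}
for every weighted basis. Semistability corresponds to the weak inequality.

Let $\Gamma$ be the semigroup generated by $2$ and $2g+1$, including $0$, and let
$\Gamma_d=\Gamma\cap[0,d]$. This set has $r$ elements, with sum $\frac12d(d+1)-g^2$.
Expanding gives
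\begin{equation} \label{idA}
\kappa\sum_{n\in\Gamma_d}n\ -\sum_{N\in\Gamma_{md}}N\ =\ \frac{(m-1)g\,\Phi}{2r}\,.
\end{equation}

\section{Hilbert slope stability} \label{sec:slope}

The first implication is the argument of \cite{RT}, carried out for fixed $m$.

\begin{prop} \label{easy}
If the $m$th Hilbert point of $(X,L)$ is (semi)stable then $(X,L)$ is $m$-slope
(semi)stable.
\end{prop}

\begin{proof}
We may assume that $H^0(L\otimes\I_Z)\ne0$, as otherwise $H^m_c(\I_Z)=0$. Take a basis
adapted to the subspaces $H^0(L\otimes\I_Z^j)$, $0\le j\le c$. Give each basis vector
the weight $c-j$, where $j\le c$ is maximal such that it lies in
$H^0(L\otimes\I_Z^j)$. A monomial of weight $t$ then lies in
$H^0(L^m\otimes\I_Z^{mc-t})$, so
$$
\sum_j\rho_j=\sum_{j=1}^c\big(r-h^0(L\otimes\I_Z^j)\big),\qquad
w\ge\sum_{j=1}^{mc}\big(r_m-h^0(L^m\otimes\I_Z^j)\big).
$$
Substituting in (\ref{HM}) gives the slope inequality.
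\end{proof}

\begin{thm} \label{main}
Fix $g\ge1$, $d\ge2g+1$ and $m\ge2$. The following are equivalent.
\begin{enumerate}
\item Every $(X,L)$ of genus $g$ and degree $d$ has stable $m$th Hilbert point.
\item Every $(X,L)$ of genus $g$ and degree $d$ is $m$-slope stable.
\item $md(d-2g)>2g(d+1-g)$.
\end{enumerate}
They remain equivalent with ``semistable" in place of ``stable" and $\ge$ in place
of $>$.
\end{thm}

Proposition \ref{easy} gives (1)$\,\Rightarrow\,$(2). For (2)$\,\Rightarrow\,$(3), let
$X$ be a double cover of $\PP^1$ with a ramification point $p$, and take $L=\O(dp)$,
$Z=p$ and $c=d$. The Weierstrass semigroup of $p$ is $\Gamma$, so the two sums in
(\ref{slope}) are $dr-\sum_{\Gamma_d}n$ and $mdr_m-\sum_{\Gamma_{md}}N$. By (\ref{idA}),
$H^m(X)-H^m_d(\I_p)$ has the sign of $\Phi$. The implication (3)$\,\Rightarrow\,$(1)
occupies the next two sections.

\section{Simplifying arbitrary 1-parameter subgroups} \label{sec:simplify}

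Introduce a variable $x_n$ for each $n\in\Gamma_d$. The \emph{order} of a monomial
$\prod x_{n_i}$ is $\sum n_i$. Given a function $\rho$ on $\Gamma_d$, its \emph{weight}
is $\sum\rho(n_i)$. Every $N\in\Gamma_{md}$ is the order of a monomial of degree $m$;
explicit ones are listed in Section \ref{sec:converse}.

\begin{defn}
A real function $\rho$ on $\Gamma_d$ is \emph{admissible} if $\rho(0)=0$, if $\rho$ is
nondecreasing on the even elements and on the odd elements, and if
$\rho(n-1)\le\rho(n)$ for all odd $n$. Let $C_d(\rho)$ be the sum, over $N\in\Gamma_{md}$,
of the least weight of a degree $m$ monomial of order $N$. For $g\ge2$ put
$$
\eta=\rho(2g+1)-\rho(2g),\qquad
\mu=\min_{0<i<g}\big(\rho(2i)+\rho(2g-2i)\big)-\rho(2g),
$$
and $\tau(\rho)=\min(\eta,\max(\mu,0))$. For $g=1$ put $\tau(\rho)=0$.
\end{defn}

\begin{thm} \label{compare}
For any weighted basis there is a bijection $j\mapsto n_j$ from $\{1,\ldots,r\}$ to
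$\Gamma_d$ such that $\rho(n_j):=\rho_j$ is admissible and
$$
w\le C_d(\rho)+(m-1)\tau(\rho).
$$
\end{thm}

Dividing by powers of $s_1$, we regard sections as elements of $K=\C(X)$. Let
$F_j\subset K$ be the span of the first $j$ basis vectors. All subspaces of $K$ below
are finite dimensional and contain $1$, and $UW$ denotes the span of the products. Call
$U$ \emph{birational} if it generates the field $K$, and let $\deg U$ be the degree of
the polar divisor of a general element of $U$. By Clifford's theorem and Riemann-Roch,
\begin{equation} \label{cliff}
\deg U\ge\pi(\dim U),\qquad\text{where }\ \pi(i):=\min(2i-2,\ i-1+g).
\end{equation}

The space $F_r$ is birational, and $F_2$ is not because $g\ge1$. Let $K'\subsetneq K$ be
the field generated by the largest $F_j$ which is not birational. Then $F_j$ is
birational if and only if $F_j\not\subset K'$. Put
$$
a(U)=\dim(U\cap K'),\qquad \ab(U)=\dim U-a(U).
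$$
Hopf's lemma \cite[III.1]{ACGH} says that the image of a complex bilinear map without
zero divisors, on spaces of dimensions $i,j\ge1$, spans at least $i+j-1$ dimensions.
Applied to multiplication in $K$, in $K'$, and on the $K'$-vector space $K/K'$, it gives
\begin{equation} \label{hopf}
\begin{gathered}
\dim UW\ge\dim U+\dim W-1,\qquad a(UW)\ge a(U)+a(W)-1,\\
\ab(UW)\ge a(U)+\ab(W)-1\quad\text{if }\ \ab(W)>0.
\end{gathered}
\end{equation}
For birational factors we use a variant of Castelnuovo's lemma.

\begin{lem} \label{cast}
Let $F$ be birational of dimension $i$, and let $U\supseteq F$. Then
$\dim FU\ge\dim U+\pi(i)$, unless $U=F$ and $i\le g+1$. In that case
$\dim FU\ge\dim U+\pi(i)-1$.
\end{lem}

\begin{proof}
Let $D$ be the set of zeros of a general $s\in F$. It consists of $\deg F$ points, none
of them a pole of $U$. By the general position theorem \cite[III.1]{ACGH}, any $i-1$ of
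them impose independent conditions on $F$. Since $sU$ vanishes on $D$, the difference
$\dim FU-\dim U$ is at least the rank of $FU\to\C^D$.

Take at most $2i-3$ points of $D$, and let $p$ be one of them. Split the others into two
sets of size at most $i-2$. Each set is killed by an element of $F$ which is nonzero at
$p$, and we multiply these two elements. This shows that the rank is at least
$\min(\deg F,2i-3)$. By (\ref{cliff}) this settles the case $U=F$.

If $U\ne F$, choose $F\subset F^+\subseteq U$ with $\dim F^+=i+1$. We claim that any $i$
points of $D$ impose independent conditions on $F^+$. A general $(i-1)$-tuple of points
of $X$ lies on a general hyperplane section for $F^+$. So by the general position
theorem for $F^+$, there is a proper closed subset $B\subset X^{i-1}$ such that a tuple
outside $B$, together with any further point of $X$, imposes $i$ conditions on $F^+$.
Now any $i-1$ points of $D$ determine $s$ up to scale, and $\dim\PP(F)=i-1>\dim B$.
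Hence a general $D$ contains no tuple from $B$, which proves the claim. We may therefore
use sets of sizes $i-2$ and $i-1$ in the argument above, and the rank is at least
$\min(\deg F,2i-2)\ge\pi(i)$.
\end{proof}

Next we construct the bijection. It depends on the position of the flag $F_\bullet$
relative to $K'$.

\begin{lem} \label{labels}
There is a bijection $j\mapsto n_j$ onto $\Gamma_d$ making $\rho$ admissible, and there
are subspaces $W_{n_j}\subseteq F_j$, such that each $n=n_j$ has one of two types:
\begin{itemize}
\item[(I)] $n$ is even, $W_n\subset K'$ and $\dim W_n=\frac n2+1$;
\item[(II)] $W_n=F_j$ is birational, $n\le\pi(j)$, and $\ab(W_n)\ge\frac{n+1}2-g$ if $n$
is odd.
\end{itemize}
Moreover $n_j=2j-2$ for $j\le g+1$, and $n_{g+2}=2g+1$ if $F_{g+1}$ is birational.
\end{lem}

\begin{proof}
Put $o_0=0$ and
$$
o_j=\min\Big(\ab(F_j),\ \max\big(0,\lfloor(j-g)/2\rfloor\big)\Big).
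$$
This sequence increases in steps of $0$ or $1$. Set $n_j=2g-1+2o_j$ if $o_j>o_{j-1}$, and
$n_j=2(j-1-o_j)$ otherwise. The even elements of $\Gamma$ are then used in increasing
order, and so are the odd ones.

Since $[K:K']\ge2$ we have $2(a(F_r)-1)\le\deg(F_r\cap K')\le d$. Hence
$\ab(F_r)\ge\lceil d/2\rceil-g=\lfloor(r-g)/2\rfloor$. So $o_r=\lceil d/2\rceil-g$, which is
the number of odd elements of $\Gamma_d$, and we have a bijection.

Suppose that $n_j$ is odd. Then $1\le o_j\le\ab(F_j)$ and $2o_j\le j-g$, so (II) holds with
$W_{n_j}=F_j$. The number of even labels already used is $j-o_j\ge o_j+g=(n_j+1)/2$. So
$n_j-1$ is among them, and $\rho$ is admissible.

Suppose that $n_j$ is even. If $o_j=\ab(F_j)$ then (I) holds with $W_{n_j}=F_j\cap K'$. If
$o_j<\ab(F_j)$ then $F_j$ is birational and $2o_j\ge\max(0,j-g-1)$, so (II) holds. The last
sentence of the lemma follows from the formula for $o_j$.
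\end{proof}

Call a monomial \emph{exceptional} if $2g$ has type (II) and, apart from powers of $x_0$,
the monomial is $x_{2g}^k$ with $k\ge2$.

\begin{lem} \label{mono}
Let $\prod x_{n_i}$ be a monomial of any degree and of order $N$, and put
$W=\prod W_{n_i}$.
\begin{enumerate}
\item $\dim W\ge\frac N2+1$.
\item If some factor has type \textup{(II)} then $\dim W\ge N+1-g$, unless the monomial is
exceptional, when $\dim W\ge N-g$.
\item If $N$ is odd then $\ab(W)\ge\frac{N+1}2-g$.
\end{enumerate}
\end{lem}

\begin{proof}
As $W_0=\C$ we can discard the factors $x_0$. Both types have $\dim W_n\ge\frac n2+1$, so
(1) follows from (\ref{hopf}).

For (2), start from the largest factor $U=W_n=F_j$ of type (II). It has dimension
$j\ge n+1-g$. Multiply $U$ by the other factors $W_{n'}$ one at a time, leaving any
further copies of $W_n$ until last. A factor of type (I) raises both $a(U)$ and $\ab(U)$ by
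at least $n'/2$. A factor of type (II) is contained in $U$, so by Lemma \ref{cast} it
raises $\dim U$ by at least $n'$, with a possible loss of $1$ if $U=W_{n'}$ has dimension
at most $g+1$. This loss can occur only at the first step, and only if every factor is
$x_n$ with $n=2j-2$ and $j\le g+1$. If $j\le g$ it is absorbed, because then $j\ge n+2-g$.
If $j=g+1$ the monomial is exceptional.

For (3), a factor $x_{n'}$ of type (I) raises $\ab$ by at least $n'/2$, so we may assume
that all factors have type (II). The case of one factor is part of Lemma \ref{labels}.
Otherwise write $W=W_nW'$, where $W'$ comes from a monomial containing an odd variable.
That monomial is not exceptional. Apply the last inequality of (\ref{hopf}) in both orders
and add. By (2) this gives
$$
2\ab(W)\ge\dim W_n+\dim W'-2\ge N-2g,
$$
and (3) follows since $N$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
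Fix $t\ge0$, and consider the degree $m$ monomials in the $x_n$ of weight at most $t$.
Their spaces $W$ lie in $U_t$. Let $E$ be the largest even order among them and $O$ the
largest odd order, with $O=2g-1$ if there is none. The number of orders which occur is at
most
$$
\nu(t):=\Big(\frac E2+1\Big)+\Big(\frac{O+1}2-g\Big).
$$
Therefore $\int_0^\infty(r_m-\nu(t))dt\le C_d(\rho)$. By (\ref{w}) it suffices to show that
\begin{equation} \label{goal}
\int_0^\infty\big(\nu(t)-\dim U_t\big)dt\le(m-1)\tau.
\end{equation}

Lemma \ref{mono} gives $\dim U_t\ge\nu(t)$ in each of three cases.
\begin{itemize}
\item No odd order occurs. Use (1).
\item An odd order occurs, and $E$ is attained by a monomial with all factors of type (I).
Then $a(U_t)\ge\frac E2+1$ by (1), and $\ab(U_t)\ge\frac{O+1}2-g$ by (3).
\item An odd order occurs, and $E$ is attained by a nonexceptional monomial with a factor
of type (II). Then $\dim U_t\ge\max(E,O)+1-g\ge\nu(t)$ by (2), as $E\ne O$.
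\end{itemize}
If $2g$ has type (I) there are no other cases, and we are done. So suppose that $F_{g+1}$
is birational, which forces $g\ge2$.

In the remaining case an odd order occurs and $E=2gk$ is attained only by
$x_{2g}^kx_0^{m-k}$, where $2\le k\le m$. By (2), $\dim U_t\ge\max(E-1,O)+1-g$. This is
at least $\nu(t)-1$, and at least $\nu(t)$ if $O>E$. Comparing with
$x_{2g}^{k-1}x_{2g+1}x_0^{m-k}$, we see that a loss of $1$ requires $0\le t-k\rho(2g)<\eta$.
If $k<m$ it also requires $t-k\rho(2g)<\mu$, since otherwise some
$x_{2g}^{k-1}x_{2i}x_{2g-2i}x_0^{m-k-1}$ attains $E$. So these values of $t$ contribute at
most $\eta+(m-2)\tau$ to (\ref{goal}).

It remains to recover $\eta-\tau$. We claim that
$$
\dim U_t\ge\nu(t)+1\qquad\text{for }\ \rho(2g)+\tau\le t<\rho(2g+1).
$$
Since $n_{g+2}=2g+1$, only $x_0,x_2,\ldots,x_{2g}$ have weight at most $t$. So
$\nu(t)=\frac E2+1$ and $E\ge2g$. If the interval is nonempty then $\tau\ge\mu$, so the order
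$2g$ is attained by some $x_{2i}x_{2g-2i}x_0^{m-2}$ with $0<i<g$. Hence $E$ is attained by a
monomial with at least two factors other than $x_0$. If all its factors have type (I), then
$a(U_t)\ge\frac E2+1$ and $\ab(U_t)\ge\ab(F_{g+1})\ge1$. Otherwise consider the first
multiplication in the proof of Lemma \ref{mono}(2). For type (I) it adds at least $n'$
dimensions, where $n'\ge2$. For type (II) it adds at least $n'-1$, where $n'\ge4$. In both
cases this is at least $\frac{n'}2+1$, and (\ref{hopf}) for the remaining factors gives
$\dim U_t\ge\frac E2+2$. This proves the claim and (\ref{goal}).
\end{proof}

\section{The converse} \label{sec:converse}

By (\ref{HM}) and Theorem \ref{compare}, the following result completes the proof of
Theorem \ref{main}.

\begin{thm} \label{model}
Let $\rho\ne0$ be admissible on $\Gamma_d$, and put
$$
D_d(\rho)=\kappa\sum_{n\in\Gamma_d}\rho(n)-C_d(\rho)-(m-1)\tau(\rho).
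$$
Then $D_d(\rho)>0$ if $\Phi>0$, and $D_d(\rho)\ge0$ if $\Phi=0$.
\end{thm}

We need two lemmas. The first reduces the problem to degrees next to the wall $\Phi=0$.

\begin{lem} \label{step}
Let $d'\in\{d-1,d-2\}$ be even with $d'>2g$. If $D_{d'}$ is positive on nonzero admissible
functions, then so is $D_d$.
\end{lem}

\begin{proof}
Let $\bar\rho$ be the mean of $\rho$ on $\Gamma_{d'}$. From the definition of $\kappa$,
$$
\kappa(d')\sum_{\Gamma_{d'}}\rho=\kappa\sum_{\Gamma_{d'}}\rho+(d-d')(\kappa-m^2)\bar\rho,
$$
and $\kappa\ge m^2$. If $d=d'+1$, the orders above $md'$ are those of $x_{d'}^{m-k}x_d^k$
for $1\le k\le m$. Hence
$$
D_d(\rho)\ge D_{d'}(\rho)+(\kappa-m^2)\big(\rho(d)-\bar\rho\big)
+\tbinom m2\big(\rho(d)-\rho(d')\big).
$$
Each term is nonnegative, because $d$ is odd and so $\rho(d)$ is the maximum of $\rho$. If
$d=d'+2$ we use these monomials and also $x_{d'}^{m-k}x_{d-1}x_d^{k-1}$, and obtain
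\begin{multline*}
D_d(\rho)\ge D_{d'}(\rho)+(\kappa-m^2)\big(\rho(d-1)+\rho(d)-2\bar\rho\big)\\
+m(m-1)\big(\rho(d-1)-\rho(d')\big).
\end{multline*}
On $\Gamma_{d'}$ we have $\rho\le\rho(d-1)$. On its even elements, which are the majority, we
also have $\rho\le\rho(d)$. So again each term is nonnegative.

In both cases the first or the last term is positive, unless $\rho$ is supported at
$d=d'+2$. But then $\tau=0$ and $C_d(\rho)\le\binom{m+1}2\rho(d)<\kappa\rho(d)$.
\end{proof}

The second lemma says that odd degrees keep away from the wall. Its proof is the
classical descent between the two roots of a quadratic equation.

\begin{lem} \label{descent}
If $d$ is odd then $\Phi\ge m$ or $\Phi\le2-m$.
\end{lem}

\begin{proof}
We have $2\Phi=G(d-2g,d)$, where $G(u,v)=u(u+2)-v(v+2)+2muv$. Among pairs of odd integers
with $G(u,v)=2\Phi$, choose one with $|u|+|v|$ minimal. The value of $G$ is unchanged if we
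replace $v$ by $v'=2mu-2-v$, or $u$ by $u'=-2mv-2-u$. Hence $|v'|\ge|v|$ and $|u'|\ge|u|$.

If $uv>0$ then $v+v'=2(mu-1)$ has the sign of $v$, and therefore so has $v'$. Thus
$vv'\ge2|mu-1|-1$, and $G=u(u+2)+vv'\ge2m$ for either sign of $u$. If $uv<0$ then
$u+u'=-2(mv+1)$ has the sign of $u$, and in the same way $uu'\ge2|mv+1|-1\ge2m-3$. Thus
$G=-v(v+2)-uu'\le4-2m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let $d'$ be the even one of $d-1$ and $d-2$. Note that $\Phi(2g)<0$. By Lemma \ref{step} and
induction on $d$ we may assume that
\begin{equation} \label{initial}
\Phi(d')\le0\le\Phi(d).
\end{equation}
Put $b=\lfloor d/2\rfloor$ and $q=\lceil d/2\rceil-g$. The variables are $x_{2i}$ for
$0\le i\le b$, and $x_{2i+1}$ for $i\in J:=\{g,\ldots,g+q-1\}$.

\medskip\noindent\emph{The convex hull.}
Let $f$ be the largest convex function on $[0,b]$ with $f(i)\le\rho(2i)$ for all $i$. It is
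nondecreasing, and $f(0)=0$. The numbers
$$
\varepsilon_i=\rho(2i)-f(i)\quad(0\le i\le b),\qquad \eta_i=\rho(2i+1)-f(i)\quad(i\in J)
$$
are nonnegative. Put $\varepsilon=\sum\varepsilon_i$. Choose $\sigma\ge0$ so that
$\varphi(x)=f(x)-2\sigma x$ satisfies $\sum_{i=0}^b\varphi(i)=0$. Since $\varphi(x)/x$ is
nondecreasing, $\varphi$ is first nonpositive and then nonnegative, and $\varphi(b)\ge0$.

Define the \emph{excess} of a monomial to be its weight minus $\sigma$ times its order. The
excesses of the even variables sum to $\varepsilon$, and that of $x_{2b}$ is $\varphi(b)$. The
excess of $x_{2i+1}$ is
$$
\Delta_i=\varphi(i)+\eta_i-\sigma.
$$

For $k\ge1$ and $0\le l\le kb$, choose adjacent vertices $u<v$ of the graph of $f$ with
$ku\le l\le kv$. Write $l=(k-1-j)u+jv+i$ with $0\le j<k$ and $u\le i\le v$. The monomial
$M_k(l)=x_{2u}^{k-1-j}x_{2v}^jx_{2i}$ has degree $k$, order $2l$ and weight
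$kf(l/k)+\varepsilon_i$. Each $i$ which is not a vertex occurs for exactly $k$ values of $l$,
and $\varphi$ is linear between integers. Therefore
\begin{equation} \label{excess}
\sum_{l=0}^{kb}\operatorname{excess}M_k(l)=k\varepsilon+k\sum_{l=0}^{kb}\varphi(l/k)
=k\varepsilon-\tbinom k2\varphi(b).
\end{equation}

\medskip\noindent\emph{Choosing the monomials.}
We choose at random one monomial of each order in $\Gamma_{md}$. The expected total weight
is then an upper bound for $C_d(\rho)$.

For the even orders up to $2mb$ take the $M_m(l)$. Next choose, uniformly at random, a
monotone lattice path between the extreme corners of $\{0,\ldots,(m-1)b\}\times J$, and take
$M_{m-1}(l)\,x_{2i+1}$ for each point $(l,i)$ on it. The path has $P=(m-1)b+q$ points. The
numbers of points in the successive rows form a uniformly random composition of $P$, and
likewise for the columns. So on average each $i$ occurs $P/q$ times, and each $l$ occurs
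$\omega=P/((m-1)b+1)$ times. Note that
\begin{equation} \label{omega}
0\le(m-1)(\omega-1)\le(q-1)/b<1.
\end{equation}
If $d$ is even we now have every order once, and the total number of odd factors is $T:=P$.

If $d$ is odd we add $x_{2b}^{m-k}x_d^k$ for $2\le k\le m$. These contain $\binom{m-1}2$
factors $x_{2b}$, and the total number of odd factors becomes $T:=P+\binom{m+1}2-1$. When
$q\ge2$ the variable $x_d$ now occurs more than $T/q$ times on average. To correct this,
consider a second choice, in which the path is conditioned to enter its last row at its last
step. The rest of the path is then uniform in a rectangle with $q-1$ rows, for which
(\ref{omega}) still holds. The monomials $x_{2b}^{m-k}x_d^k$, $1\le k\le m$, contain
$\binom m2$ factors $x_{2b}$, and they contain all $\binom{m+1}2$ occurrences of $x_d$.

Since $2T=md-2g$ for even $d$ and $2T=md+m^2-2g$ for odd $d$, expanding gives
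\begin{equation} \label{idB}
s:=\kappa q-T=\frac{m-1}{2r}\cdot
\begin{cases}\Phi&\text{if $d$ is even,}\\ \Phi+m(g-1)&\text{if $d$ is odd.}\end{cases}
\end{equation}
In the second choice each odd variable other than $x_d$ occurs $(P-1)/(q-1)$ times on
average. This is the ratio $T/q$ for the even degree $d-1$. By (\ref{idB}) and
(\ref{initial}) it is at least $\kappa(d-1)\ge m^2$. So here $x_d$ occurs fewer than $T/q$
times, and a suitable mixture of the two choices uses every odd variable $T/q$ times on
average.

Put $\beta=\binom m2+\binom{m-1}2=(m-1)^2$ if $d$ is even, and $\beta=0$ if $d$ is odd. By
(\ref{excess}) and (\ref{omega}), in all cases the expected total excess is at most
$$
\Big(2m-1+\frac{q-1}b\Big)\varepsilon-\beta\varphi(b)+\frac Tq\sum_{J}\Delta_i.
$$
Now $\sum_{\Gamma_d}\rho=\sigma\sum_{\Gamma_d}n+\varepsilon+\sum_J\Delta_i$. So (\ref{idA})
yields
\begin{equation} \label{key}
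D_d(\rho)\ge\frac{(m-1)g\Phi}{2r}\,\sigma+\frac sq\sum_J\Delta_i+\beta\varphi(b)
+\alpha\varepsilon-(m-1)\tau,
\end{equation}
where
$$
\alpha=(m-1)^2+\frac{m(m-1)(g-1)}r-\frac{q-1}b>0.
$$
The right hand side of (\ref{key}) is the sum of
\begin{gather*}
A_1=\Big(\frac{(m-1)g\Phi}{2r}-s\Big)\sigma,\qquad
A_2=\beta\varphi(b)+\frac sq\sum_J\varphi(i),\\
A_3=\frac sq\sum_J\eta_i+\alpha\varepsilon-(m-1)\tau.
\end{gather*}

\medskip\noindent\emph{The term $A_1$.}
By (\ref{idB}) this is $(m-1)(g-1)\sigma/2r$ times $\Phi$ if $d$ is even, and times $\Phi-m$ if
$d$ is odd. By Lemma \ref{descent} it is nonnegative except when
\begin{equation} \label{last}
d\text{ is odd},\qquad \Phi=0,\qquad m=2,\qquad g\ge2.
\end{equation}
We return to this case at the end.

\medskip\noindent\emph{The term $A_2$.}
For odd $d$ we have $J=\{g,\ldots,b\}$, so $\sum_J\varphi(i)\ge0$ and $A_2\ge0$. For even $d$ we
have $J=\{g,\ldots,b-1\}$. Monotonicity of $\varphi(i)/i$ gives
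$$
\frac{\sum_J\varphi(i)}{\sum_Ji}\ \ge\ \frac{\sum_{i<b}\varphi(i)}{\sum_{i<b}i}
\ =\ -\frac{2\varphi(b)}{b(b-1)}\,.
$$
So $A_2\ge0$ provided that
\begin{equation} \label{need}
s\,(g+b-1)\le(m-1)^2\,b(b-1).
\end{equation}
If $q=1$ then $b=g+1$, $r\ge4$ and $\Phi=4m(g+1)-2g(g+3)\le4(m-1)b$. Hence
$s\le\frac12(m-1)^2b$, which is (\ref{need}). If $q\ge2$, apply (\ref{idB}) in degree $d-2$. By
(\ref{initial}) it gives $T-m\ge\kappa(d-2)\,(q-1)\ge\kappa\cdot(q-1)$. As $r\ge b+3$,
$$
s\le\kappa-m=\frac{m(m-1)d}r\le\frac{4(m-1)^2b}{b+3}\,.
$$
Then (\ref{need}) follows from $4(g+b-1)\le8b-12\le(b+3)(b-1)$.

\medskip\noindent\emph{The term $A_3$.}
We show that $A_3\ge0$, and that when $s>0$ equality forces all the $\varepsilon_i$ and $\eta_i$
to vanish. This is clear for $g=1$, where $\tau=0$. For $g\ge2$, convexity gives
$f(i)+f(g-i)\le f(g)$, so $\mu\le\varepsilon_i+\varepsilon_{g-i}$ for $0<i<g$. Averaging over $i$
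gives $\tau\le2\varepsilon/(g-1)$. So it is enough to know that
\begin{equation} \label{alpha}
\alpha>2(m-1)/(g-1).
\end{equation}
\begin{itemize}
\item If $g\ge3$ and $m\ge3$ then $\alpha>(m-1)^2-1\ge m-1$, giving (\ref{alpha}).
\item If $g\ge3$ and $m=2$ then $\Phi$ is positive in all degrees $\ge3g$, so $d\le3g+1$ by
(\ref{initial}). Hence $2(g-1)/r\ge\frac12>(q-1)/b$ and $\alpha>1$, giving (\ref{alpha}).
\item If $g=2$ then $\Phi(6)>0$, so $d\le6$ and $q=1$. Hence $\alpha>(m-1)^2$, giving
(\ref{alpha}) for $m\ge3$.
\end{itemize}
There remains $g=m=2$. Here $d=6$, $s=\frac25$ and $\alpha=\frac75$. Since also
$\tau\le\eta\le\eta_2$, we have $\tau\le\frac13\eta_2+\frac43\varepsilon$. So
$A_3\ge\frac1{15}(\eta_2+\varepsilon)$.

\medskip\noindent\emph{Strictness.}
We have shown that $D_d(\rho)\ge0$ outside the case (\ref{last}). Suppose that $\Phi>0$ and
$D_d(\rho)=0$. Then each $M_m(l)$ has the least weight among monomials of its order. Also
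$s>0$ and $A_3=0$, so $\rho(2i)=f(i)$ and $\rho(2i+1)=f(i)$ wherever these are defined. As
$\rho\ne0$, convexity gives $f(b)>f(b-1)$.

If $d$ is even, $x_{d-1}^2x_d^{m-2}$ has smaller weight than $M_m(mb-1)$. If $d$ is odd and
$q\ge2$, then $x_{d-2}x_dx_{2b}^{m-2}$ has smaller weight than $M_m(mb)$. If $d=2g+1$ then
$\Phi>0$ forces $m\ge3$, and $x_d^2x_{2b-2}x_{2b}^{m-3}$ has smaller weight than $M_m(mb)$. In
each case the two monomials have the same order, a contradiction.

\medskip\noindent\emph{The case \textup{(\ref{last})}.}
Here $q\ge2$, since $\Phi(2g+1)=2-2g^2<0$. So $g\ge3$ and (\ref{alpha}) holds. If
$\sum_J\Delta_i\ge0$ then (\ref{key}) already gives $D_d(\rho)\ge0$.

Otherwise we change the monomials. For the odd orders use the unconditioned random path.
For the even orders up to $4g$ use the $M_2(l)$. Their total excess is at most $2\varepsilon$,
because the initial partial sums of $\varphi(l/2)$ are nonpositive. For the even orders from
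$4g+2$ to $2d$ use $x_{2i+1}x_{2j+1}$ along a uniformly random path in $J\times J$. The odd
variables still occur equally often on average, and there are now $T+4q-4$ odd factors. So
(\ref{key}) holds with $s-4q+4$ in place of $s$. This is negative, as $s=(g-1)/r<1$. Hence
$D_d(\rho)\ge0$ again.
\end{proof}

\section{Chow stability} \label{sec:chow}

We now allow $d\le2g$. Give a basis $s_1,\ldots,s_r$ of $H^0(L)$ integer weights
$\lambda_1\ge\ldots\ge\lambda_r=0$, not all zero. The sections $t^{\lambda_j}s_j$ generate an
ideal $I$ of finite colength on $X\times\C$. Let $e(I)$ be the sum of its Hilbert-Samuel
multiplicities. By \cite[Theorem 2.9]{Mu}, $X\subset\PP^{r-1}$ is Chow stable if and only if
\begin{equation} \label{mum}
e(I)<\frac{2d}r\sum_j\lambda_j
\end{equation}
for all such choices. Semistability corresponds to the weak inequality.

Let $b_j$ be the degree of the base divisor of $s_j,\ldots,s_r$, and let $\psi$ be the largest
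nonincreasing convex function on $[0,\infty)$ with $\psi(b_j)\le\lambda_j$ for all $j$. The
estimate of Mumford and Gieseker (\cite[\S4]{Mu}, \cite[\S2]{Mo}) is
\begin{equation} \label{gies}
e(I)\le2\int_0^\infty\psi(x)\,dx.
\end{equation}

For an effective divisor $B$ write $\delta(B)=r-h^0(L(-B))$. Then $X$ is \emph{Chow slope
stable} in the sense of \cite[\S7]{RT} when
\begin{equation} \label{cs}
\sum_{i=1}^c\delta(iZ)>\frac rd\cdot\frac{c^2\deg Z}2
\end{equation}
for all effective divisors $Z\ne0$ and all integers $0<c\le d/\deg Z$.

\begin{thm} \label{chow}
Consider smooth curves of genus $g\ge1$ embedded by complete linear systems of degree $d$.
\begin{enumerate}
\item If $d\ge2g$, every such curve is Chow stable.
\item If $g\ge11$ and $g+4\le d\le2g-1$, some such curve is not Chow semistable.
\item If $g\ge11$ and $d=2g-1$, some such curve is Chow slope stable but not Chow semistable.
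\end{enumerate}
\end{thm}

\begin{proof}
(1) For $d>2g$ this is \cite[Theorem 4.15]{Mu}. For $d=2g$ we follow Mumford's argument and
examine the case of equality. Here $r=g+1\ge3$. By (\ref{cliff}) we have $b_j\le2j-2$, and
$b_2\le1$ since $L$ is very ample. Put $S=\sum_{j=1}^r\psi(2j-2)$. As $\psi$ is convex and
$\psi(2g)=0$, we have $S\le\frac12r\psi(0)$. The trapezium rule in (\ref{gies}) then gives
$$
e(I)\le4S-2\psi(0)\le\frac{2d}rS,\qquad\text{while}\qquad
\sum_j\lambda_j\ge S+\psi(1)-\psi(2).
$$
If (\ref{mum}) failed we would have $S=\frac12r\psi(0)$ and $\psi(1)=\psi(2)$. The first makes
$\psi$ linear on $[0,2g]$, and the second then makes it zero. So $e(I)=0$ and (\ref{mum}) holds
after all.

\smallskip
(2) Let $X$ be hyperelliptic with degree $2$ pencil $H$, and let $y\ne y'$ be conjugate points.
Put $n=d-g-2\ge2$, $k=2g+4-d\ge5$ and $\ell=n+k=g+2$. The line bundle $L=\O(nH+ky)$ has degree
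$d=\ell+n$.

For any points $p,p'$, the dual of $H^1(L(-p-p'))$ is $H^0(\O(D-3y))$, where
$D=(k-3)y'+p+p'$. Since $\deg D\le g-1$, the divisor $D$ is special. So the members of $|D|$ are
obtained by moving the conjugate pairs contained in $D$, and none of them contains $3y$. Hence
$L$ is nonspecial and very ample, and $r=n+3$.

A basis of $H^0(L)$ consists of two sections vanishing to orders $0$ and $1$ at $y$, and
sections from $|nH|+ky$ vanishing to order $k+i$ at $y$ and order $i$ at $y'$, for $0\le i\le n$.
Give each the weight $\ell-\operatorname{ord}_y$. Then $I$ lies in the $\ell$th power of the
maximal ideal at $(y,0)$, and in the $n$th power at $(y',0)$. Thus $e(I)\ge\ell^2+n^2$, while
$2\sum\lambda_j=4\ell-2+n(n+1)$. Therefore
$$
r\,e(I)-2d\sum\lambda_j\ \ge\ \ell\big((n-1)(k-6)-4\big)+2n(n+1).
$$
For $k=5$ the right hand side is $n^2-6n-15$, with $n\ge8$. For $k=6$ it is $2(n-4)(n+3)$, with
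$n\ge7$. For $k\ge7$ we have $(n-1)(k-6)\ge\ell-8\ge5$. So it is always positive, and $X$ is not
Chow semistable.

\smallskip
(3) Take the curve of (2) with $d=2g-1$, so that $k=5$, $r=g$ and $r/d=\frac12+\frac1{2d}$. With
$z=\deg Z$, the inequality (\ref{cs}) reads
\begin{equation} \label{cs2}
\sum_{i=1}^c\delta(iZ)>\frac{zc^2}4+\frac{zc^2}{4d}\,.
\end{equation}
By (\ref{cliff}), $\delta(B)\ge\lfloor\frac12\deg B\rfloor$ whenever $\deg B\le d$. So it suffices
to show that $\frac c2(z-zc/d)$ exceeds the number of $i\le c$ with $iz$ odd. Recall that
$zc\le d$. If $z$ is even, that number is $0$ and we are done. If $z\ge3$ then
$\frac c2(z-zc/d)\ge c\ge\lceil c/2\rceil$, and equality throughout would force $c=1$ and $d=3$.

It remains to treat a single point $Z=p$. Here $\delta(ip)$ is the number of vanishing orders of
$H^0(L)$ at $p$ which are less than $i$. If $p$ is a Weierstrass point, these orders include $1$
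and $0,2,\ldots,2g-6$. So $\delta(ip)\ge(i+1)/2$ for $i\le d-2$, and $\delta(ip)\ge(i-1)/2$ for
$i=d-1,d$. The left hand side of (\ref{cs2}) therefore exceeds $\frac14(c^2+c)$, which is enough.

At any other point the orders include $0,1,\ldots,g-3$ if $p\ne y$, and $0,1,5,6,\ldots,g+2$ if
$p=y$. So $\delta(ip)\ge\min(i,2)$ and $\delta(ip)\ge\min(i-3,g-2)$. The left hand side of
(\ref{cs2}) is then at least $2c-1$ for $c\le4$, and at least $\frac12(c^2-5c+18)$ for
$5\le c\le g+1$. These exceed $\frac{11}{42}c^2$, which bounds the right hand side as $g\ge11$.
For $g+1\le c\le d$ our lower bound is linear in $c$ and the right hand side is convex, so only
$c=d$ needs checking. There the inequality is
$$
6+\tfrac12(g-1)(g-2)+(g-2)^2>\tfrac12g(2g-1),
$$
that is $g^2-10g+22>0$.
\end{proof}

\section{Examples} \label{sec:egs}

\subsection{The two ends of the range}
The right hand side of (\ref{wall}) decreases with $d$, and at $d=2g+1$ it lies in
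$[g+1,g+2)$. So the least $m$ for which Gieseker's theorem holds for all curves of genus $g$ and
all $d\ge2g+1$ is $m=g+2$.

At the other end, all curves of genus $g$ and degree $d\ge2g+1$ have stable $m$th Hilbert point
for \emph{every} $m\ge2$ if and only if
$$
d>\frac{3g+\sqrt{5g^2+4g}}2\,.
$$
The bound is asymptotic to $\frac12(3+\sqrt5)g$. For $g\ge2$ it is satisfied whenever $d\ge3g$.

\subsection{Pluricanonical curves}
For $L=K_X^\nu$ with $\nu\ge3$ and $g\ge2$ we have $d\ge3g$, so every Hilbert point with $m\ge2$
is stable. For $L=K_X^2$ and $g\ge3$, condition (\ref{wall}) becomes
$$
m>\frac{3g}{4(g-2)}\,.
$$
Hence every smooth bicanonical curve has stable $m$th Hilbert point for all $m\ge2$, except when
$(g,m)=(3,2)$. In that case the hyperelliptic curves are unstable, since $K_X^2=\O(8p)$ for a
Weierstrass point $p$. The wall in genus $3$ is at $m=\frac94$, which is the value predicted from
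the log minimal model programme in \cite[Remark 7.3]{MS}.

\end{document}
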